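\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\B}{\mathscr{B}}
\newcommand{\V}{\mathscr{V}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ox}{\otimes}
\newcommand{\Comod}{\mathbf{Comod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Sp}{Sp}

\begin{document}
\title[Braid group actions of finite quantum groupoids]{Braid group actions of
finite quantum groupoids in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
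We prove that, in positive characteristic, the braid groups act through finite
groups on the tensor powers of any object of any braided finite tensor
category. The quasitriangular weak Hopf algebras of a given dimension are shown
to give only finitely many systems of braid group representations, up to
semisimplification. Neither semisimplicity nor non-vanishing of the global
dimension is assumed.
\end{abstract}
\maketitle

\tableofcontents

%=========================================================================%
\section{Introduction}
%=========================================================================%

The weak Hopf algebras of B\"ohm, Nill, and Szlach\'anyi~\cite{BNS}, also
called quantum groupoids, are a large source of tensor categories. By a theorem
of Hayashi~\cite{H} every fusion category arises from one, and Pastro and
Street~\cite{PS} showed that the comodules of a weak Hopf monoid in any braided
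monoidal category again form a monoidal category with duals. Passing to the
centre gives a braided category, and hence representations of the braid groups
$B_n$ and of their pure subgroups $P_n$. These representations underlie the
link invariants attached to a quantum groupoid~\cite{NTV}.

Over the complex numbers the images of these representations are often
infinite, as Jones found~\cite{J}. A braided category for which they are all
finite is said to have \emph{property F}, and Naidu and Rowell~\cite{NR}
conjectured that a complex braided fusion category has it exactly when its
Frobenius--Perron dimension is an integer. Finiteness was proved by Etingof,
Rowell, and Witherspoon~\cite{ERW} for twisted doubles of finite groups and by
Green and Nikshych~\cite{GN} for weakly group-theoretical categories. For the
converse implication see~\cite{GRR}.

In characteristic $p$ the question is one of rigidity. A finitely generated
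linear group in characteristic $p$ is finite exactly when the eigenvalues of its
elements are algebraic over $\F_p$, so what is being asked is whether the
eigenvalues of a braid can move in a family of categories. For braided fusion
categories of non-zero global dimension they cannot, because the categories
themselves do not move. This is Ocneanu rigidity, proved by Etingof, Nikshych,
and Ostrik~\cite{ENO} by an averaging argument which divides by the global
dimension. That argument is unavailable when the global dimension is zero. When
semisimplicity is dropped even its conclusion fails, as one sees from families
of restricted Lie algebras.

In this paper we show that the eigenvalues never move.

\begin{theorem}\label{thm-main}
Let $\B$ be a braided finite tensor category over an algebraically closed field
of characteristic $p>0$. For any objects $X_1,\dots,X_n$, the image of $P_n$ in
$\Aut(X_1\ox\cdots\ox X_n)$ is finite. In particular $\B$ has property F.
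\end{theorem}

For a single category defined over $\overline{\F}_p$ this says nothing. Since it
holds over every field, however, it may be applied at the generic points of a
space of structure constants, and this gives a uniform statement which has
content over finite fields too. We write $\odot$ for the tensor product of
modules over a weak Hopf algebra.

\begin{theorem}\label{thm-uniform}
Fix a prime $p$ and an integer $D$. Let $H$ range over all quasitriangular weak
Hopf algebras of dimension $D$ over all algebraically closed fields of
characteristic $p$.
\begin{enumerate}[\upshape (i)]
\item For each $n$ there is one subgroup of finite index in $P_n$ which acts
trivially on $M_1\odot\cdots\odot M_n$ for every $H$ and all finite dimensional
$H$-modules $M_i$.
\item There is a finite list of sequences $(W_n)_{n\geq1}$, where $W_n$ is a
representation of $B_n$ over $\overline{\F}_p$, with the following property.
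For every $H$ there is a sequence on the list such that, for all $n$, the
semisimplification of $H^{\odot n}$ is obtained from $W_n$ by extension of
scalars.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm-uniform} applies in particular to the centres of all fusion
categories with given fusion rules, whatever their global dimension. It falls
short of Ocneanu rigidity for those categories, since a category is not
determined by the characters of its braid representations. We do not prove that
there are finitely many fusion categories with given fusion rules in
characteristic $p$, and as far as we know this remains open.

The proof of Theorem~\ref{thm-main} uses complex geometry. A transcendental
eigenvalue gives an unbounded local system, with coefficients in a local field,
on the configuration space of $n$ points in $\C$. The harmonic maps of Gromov
and Schoen~\cite{GS} attach to such a local system a non-zero multivalued
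holomorphic one-form. This construction was developed by Katzarkov~\cite{K},
Eyssidieux~\cite{Ey}, and others, and we use it in the form given by Bakker,
Brunebarbe, and Tsimerman~\cite{BBT} and by Deng and Mese~\cite{DM}.
Brunebarbe, Klingler, and Totaro~\cite{BKT} used it to show that linear
representations have finite image when a variety has no symmetric
differentials. In our situation there are plenty of symmetric differentials,
and the new step is to treat all $n$ at once. We average over the labels of the
points with Frobenius--Perron weights, and evaluate on the motion of the points
along a polynomial vector field. The result is a holomorphic function which
depends only on the underlying \emph{set} of points. Such a function is
constant, which is an elementary counterpart of the contractibility of the Ran
space~\cite{BD,Ga}. Over $\C$, harmonic methods have been applied to braided
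fusion categories by Godfard~\cite{Go}, who uses Ocneanu rigidity as an input.

The paper is arranged as follows.

In \S\ref{sec-braid} we attach local systems to a braided finite tensor
category and show that their monodromy at infinity is finite.

The spectrum of a local system is introduced in \S\ref{sec-spec}, where we list
the four properties of it that we need.

In \S\ref{sec-collide} we describe what happens to the spectrum when two points
collide, and in \S\ref{sec-finite} we deduce Theorem~\ref{thm-main}.

Weak Hopf algebras and weak Hopf monoids are treated in \S\ref{sec-weak}, which
contains the proof of Theorem~\ref{thm-uniform}.

The results quoted from the theory of harmonic maps are stated in
Appendix~\ref{app-norms}, and the properties of the spectrum are derived from
them in Appendix~\ref{app-proofs}. The body of the paper can be read without
either.

%=========================================================================%
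\section{The local systems of a braided category}\label{sec-braid}
%=========================================================================%

Until \S\ref{sec-weak}, $k$ is an algebraically closed field of characteristic
$p>0$ and $\B$ is a braided finite tensor category over $k$ in the sense
of~\cite{EGNO}. We write as if $\B$ were strict. The braiding is $c$, and
$c^2_{X,Y}$ means $c_{Y,X}c_{X,Y}$.

%=========================================================================%
\subsection{The regular element}
%=========================================================================%

The letters $S$ and $T$, with or without subscripts, run over the finitely many
isomorphism classes of simple objects, and $Q_S$ is the projective cover of $S$.
Let $\Gr$ be the Grothendieck ring of $\B$ with real coefficients, and let
$d:\Gr\to\R$ be the Frobenius--Perron dimension. The element
$\sum_S d(S)[Q_S]$ is an eigenvector for multiplication by any $x\in\Gr$, with
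eigenvalue $d(x)$~\cite[\S6.1]{EGNO}. Dividing it by its dimension we obtain
$r=\sum_S r_S[S]$ satisfying
\begin{equation}\label{eq-r}
    r_S>0,\qquad d(r)=1,\qquad xr=d(x)r,\qquad r^2=r.
\end{equation}

The next lemma is the theorem of Vafa in the form due to Etingof~\cite{E}. We
include a version of the usual determinant argument, to make clear that it
works in characteristic $p$.

\begin{lemma}\label{lem-vafa}
For all objects $X$ and $Y$ the automorphism $c^2_{X,Y}$ has finite order.
\end{lemma}

\begin{proof}
Let $u_X,u'_X:X\to X^{**}$ be the Drinfeld isomorphisms for the braiding and for
its reverse. They satisfy $u_X\ox u_Y=u_{X\ox Y}c^2_{X,Y}$ and
$u'_X\ox u'_Y=u'_{X\ox Y}(c^2_{X,Y})^{-1}$~\cite[\S\S8.9--8.10]{EGNO}. So the
natural automorphism $\phi=u^{-1}u'$ of the identity functor satisfies
\begin{equation}\label{eq-phi}
    \phi_{X\ox Y}=(\phi_X\ox\phi_Y)(c^2_{X,Y})^2.
\end{equation}

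Let $\ell:k^\times\to\R$ be any group homomorphism. For an automorphism $f$ of
$X$, with generalized eigen-subobjects $X_\lambda$, put
\[
    L(f)=\sum_\lambda \ell(\lambda)\,d(X_\lambda)
        =\sum_S d(S)\,\ell\big(\det(f\mid\Hom(Q_S,X))\big).
\]
The first expression shows that $L(f\ox1_Z)=L(1_Z\ox f)=d(Z)L(f)$. The second
shows that $L(fg)=L(f)+L(g)$ and that $L$ is additive on exact sequences. Hence
$a(X)=L(\phi_X)$ and $b(X,Y)=L(c^2_{X,Y})$ extend to a linear and a bilinear
form on $\Gr$. The hexagon axioms and~\eqref{eq-phi} give
\begin{align*}
    b(x,yz)&=b(x,y)d(z)+d(y)b(x,z),\\
    a(xy)&=a(x)d(y)+d(x)a(y)+2b(x,y).
\end{align*}
Putting $y=z=r$ in the first identity gives $b(x,r)=0$. Putting $y=r$ in the
second then gives $a(x)=0$. For $x=[S]$ this says that the scalar $\phi_S$ is
killed by every $\ell$, so it is a root of unity.

By naturality all eigenvalues of every $\phi_X$ are roots of unity. As the
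characteristic is positive, $\phi_X$ has finite order. Finally
$\phi_{X\ox Y}$ commutes with $\phi_X\ox\phi_Y$, so the lemma follows
from~\eqref{eq-phi}.
\end{proof}

%=========================================================================%
\subsection{Configuration spaces}
%=========================================================================%

Let
\[
    U_n=\{(z_1,\dots,z_n)\in\C^n : z_i\neq z_j \text{ for } i\neq j\},
\]
so that $\pi_1(U_n)=P_n$. Put $Q=\bigoplus_S Q_S$. The functor $\Hom(Q,-)$ is
exact and faithful. We denote by
\[
    V(X_1,\dots,X_n)
\]
the local system of $k$-vector spaces on $U_n$ given by the action of $P_n$ on
$\Hom(Q,X_1\ox\cdots\ox X_n)$. The following properties are immediate from the
exactness of the tensor product and the axioms for a braiding.
\begin{enumerate}[(V1)]
\item $V(X_1,\dots,X_n)$ is an exact functor of each $X_i$.
\item Permuting the coordinates and the objects in the same way gives an
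isomorphic local system.
\item The pullback of the representation $V(X_1,X_2,X_3,\dots,X_n)$ along the
homomorphism $P_{n-1}\to P_n$ which doubles the first strand is
$V(X_1\ox X_2,X_3,\dots,X_n)$.
\end{enumerate}

\begin{definition}
A local system on a smooth connected complex quasi-projective variety $U$ is
\emph{finite at infinity} when the following holds. Whenever a holomorphic map
from the punctured disc to $U$ extends to a holomorphic map from the disc to a
projective compactification of $U$, the monodromy around the puncture has finite
order.
\end{definition}

This property passes to subquotients, to finite direct sums, and to pullbacks
along morphisms of varieties.

\begin{lemma}\label{lem-infinity}
Each $V(X_1,\dots,X_n)$ is finite at infinity.
\end{lemma}

\begin{proof}
The full twist $\Delta^2\in P_n$ acts as the product of the commuting
automorphisms $c^2_{X_1\ox\cdots\ox X_{i-1},X_i}\ox1$. It therefore has finite
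order by Lemma~\ref{lem-vafa}.

Let $z_1(t),\dots,z_n(t)$ be distinct germs of meromorphic functions at $t=0$.
We show by induction on $n$ that the braid traced out for $|t|=\epsilon$ acts
with finite order on any product of $n$ objects. This is clear for $n=1$. For
$n\geq2$, translating all the points by $-z_n(t)$ does not change the free
homotopy class of the loop. Write $z_i-z_n=t^ay_i$, where the $y_i$ are
holomorphic and do not all vanish at $0$. Our braid is $\Delta^{2a}$ times the
braid traced out by the $y_i$.

Since $y_n=0$, the values $y_i(0)$ divide the indices into at least two
clusters. For small $\epsilon$ these clusters stay in disjoint discs. So the
braid of the $y_i$ is conjugate to a tensor product of braids of the same kind
on fewer strands, and has finite order by induction. As $\Delta^2$ is central,
the result follows.
\end{proof}

%=========================================================================%
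\section{The spectrum of a local system}\label{sec-spec}
%=========================================================================%

Let $\Omega$ be an algebraic closure of the local field $\F_p(\!(\tau)\!)$, with
its absolute value. We write $TU$ for the holomorphic tangent bundle of $U$.

\begin{proposition}\label{prop-spec}
Let $V$ be a local system of $\Omega$-vector spaces of rank $N$ on a smooth
connected complex quasi-projective variety $U$, and suppose that $V$ is finite
at infinity. One can attach to each $v\in TU$ a multiset $\Sp_V(v)$ of $N$
complex numbers, depending only on the isomorphism class of $V$, so that the
following hold.
\begin{enumerate}[\upshape (S1)]
\item For each $j\geq1$ the power sum
\[
    q_j(V)(v)=\sum_{\lambda\in\Sp_V(v)}\lambda^j
\]
is a holomorphic function on $TU$, homogeneous of degree $j$ on each fibre.
\item $\Sp_V(v)$ is the union, with multiplicities, of the multisets
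$\Sp_W(v)$ over the composition factors $W$ of $V$.
\item For any morphism $f:U'\to U$ of such varieties,
$\Sp_{f^*V}(v)=\Sp_V(f_*v)$.
\item If $\Sp_V(v)$ consists of zeros for every $v$, then every eigenvalue of
every monodromy operator of $V$ has absolute value $1$.
\end{enumerate}
\end{proposition}

We call $\Sp_V$ the \emph{spectrum} of $V$. The proof is in
Appendix~\ref{app-proofs}.

Two consequences will be used. By (S1) and (S3), applied to the map to a point,
a constant local system has zero spectrum. By (S2) and the Brauer--Nesbitt
theorem, the spectrum depends only on the characteristic polynomials of the
monodromy operators.

To apply the proposition we must change coefficients. Choose a basis for each
of the countably many representations $V(S_1,\dots,S_n)$ with simple labels, and
let $k_0\subseteq k$ be the algebraic closure of the field generated by all
their matrix entries. It is countable. Fix an embedding
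\[
    \iota:k_0\longrightarrow\Omega.
\]
In the next section each $V(S_1,\dots,S_n)$ is regarded as a local system over
$\Omega$ by means of $\iota$. It is finite at infinity by
Lemma~\ref{lem-infinity}.

%=========================================================================%
\section{Collisions of points}\label{sec-collide}
%=========================================================================%

The aim of this section is the following result.

\begin{proposition}\label{prop-vanish}
For every embedding $\iota$ and all simple objects $S_1,\dots,S_n$, the spectrum
of $V(S_1,\dots,S_n)$ is zero.
\end{proposition}

%=========================================================================%
\subsection{The collision formula}
%=========================================================================%

Fix an integer $j\geq1$ and a polynomial $\xi\in\C[z]$. Moving all $n$ points
along the vector field $\xi(z)\,\partial/\partial z$ gives the vector field
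\[
    \xi_n=\sum_{i=1}^n\xi(z_i)\frac{\partial}{\partial z_i}
\]
on $U_n$. By (S1) we may define a holomorphic function on $U_n$ by
\[
    F_{S_1,\dots,S_n}(z)=q_j\big(V(S_1,\dots,S_n)\big)\big(\xi_n(z)\big).
\]
By (V2) and (S3) it is unchanged when the labels and the variables are permuted
in the same way.

\begin{lemma}\label{lem-collide}
The function $F_{S_1,\dots,S_n}$ extends holomorphically to $\C^n$, and for
$n\geq2$
\[
    F_{S_1,\dots,S_n}(z_2,z_2,z_3,\dots,z_n)
    =\sum_T\,[S_1\ox S_2:T]\;F_{T,S_3,\dots,S_n}(z_2,z_3,\dots,z_n).
\]
\end{lemma}

\begin{proof}
For $n=1$ there is nothing to prove, so let $n\geq2$ and write
$V=V(S_1,\dots,S_n)$. Let $m$ be the order of $c^2_{S_1,S_2}$, which is finite
by Lemma~\ref{lem-vafa}. Define
\[
    g(w,z_2,\dots,z_n)=(z_2+w^m,z_2,\dots,z_n).
\]
Let $U^+\subseteq\C^n$ be the Zariski open set on which $z_2,\dots,z_n$ are
distinct and $z_2+w^m\neq z_i$ for $i\geq3$. The divisor $E=\{w=0\}$ of $U^+$ is
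a copy of $U_{n-1}$, and $g:U^+\setminus E\to U_n$ is a finite unramified
covering.

A small loop around $E$ acts on $g^*V$ as $(c^2_{S_1,S_2})^m\ox1=1$. So $g^*V$
extends to a local system $V^+$ on $U^+$. A loop in $E$ may be pushed off to a
small constant value of $w$, and $g$ then sends it to the braid obtained by
doubling the first strand. By (V3) and (V1), the restriction $V^+|_E$ has the
same characteristic polynomials as
\begin{equation}\label{eq-sum}
    \bigoplus_T V(T,S_3,\dots,S_n)^{\oplus[S_1\ox S_2:T]}.
\end{equation}
A punctured disc mapping to $U^+$ as in the definition of finiteness at infinity
either lies in $E$ or, after shrinking, misses $E$. In both cases
Lemma~\ref{lem-infinity} applies, and so $V^+$ is finite at infinity.

The lift of $\xi_n$ along $g$ is
\[
    \xi^+=\frac{\xi(z_2+w^m)-\xi(z_2)}{m\,w^{m-1}}\,\frac{\partial}{\partial w}
        +\sum_{i=2}^n\xi(z_i)\frac{\partial}{\partial z_i}.
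\]
The first coefficient is a polynomial divisible by $w$. Thus $\xi^+$ is
holomorphic on $U^+$, is tangent to $E$, and restricts there to $\xi_{n-1}$. By
(S1) the function $q_j(V^+)(\xi^+)$ is holomorphic on $U^+$. By (S3) it equals
$F_{S_1,\dots,S_n}\circ g$ away from $E$, and it equals
$q_j(V^+|_E)(\xi_{n-1})$ on $E$. By (S2) and~\eqref{eq-sum}, the latter is the
right-hand side of the formula in the lemma.

Since $g$ is an open map, $F_{S_1,\dots,S_n}$ is bounded near each point at
which $z_1=z_2$ is the only coincidence. It therefore extends holomorphically
across those points, with the stated values. By symmetry it extends across every
point with exactly one coincidence. The remaining points form a subvariety of
codimension at least two, so the function extends to $\C^n$ by Hartogs' theorem.
The formula then holds everywhere by continuity.
\end{proof}

%=========================================================================%
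\subsection{Functions of finite subsets}
%=========================================================================%

\begin{lemma}\label{lem-ran}
Suppose that $f_n:\C^n\to\C$, for $n\geq1$, are symmetric holomorphic functions
such that
\[
    f_n(z_2,z_2,z_3,\dots,z_n)=f_{n-1}(z_2,z_3,\dots,z_n)
\]
for all $n\geq2$. Then the $f_n$ are all equal to one and the same constant.
\end{lemma}

\begin{proof}
The terms of a given degree $e$ in the Taylor series at the origin satisfy the
same hypotheses. So we may assume that each $f_n$ is a homogeneous polynomial of
degree $e$.

Fix $n\geq2$ and $z_1,\dots,z_n\in\C$, and put $N=n+e$. For integers $m_i\geq0$
with sum $N$, let $G(m_1,\dots,m_n)$ be the value of $f_N$ at the point in which
each $z_i$ is repeated $m_i$ times. Now $f_N$ is a polynomial of degree at most
$e$ in the power sums, and these take the values $\sum_i m_iz_i^a$. So $G$ is
given by a polynomial of degree at most $e$ on the hyperplane $\sum m_i=N$.

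If every $m_i\geq1$, the hypothesis gives $G(m_1,\dots,m_n)=f_n(z_1,\dots,z_n)$.
These points form a translate of the set of non-negative integer vectors with
sum $e$, and a polynomial of degree at most $e$ on the hyperplane is determined
by its values on that set. Hence $G$ is constant. Evaluating at $(N,0,\dots,0)$
and at $(0,N,0,\dots,0)$ gives
\[
    f_n(z_1,\dots,z_n)=f_1(z_1)=f_1(z_2).
\]
As the $z_i$ were arbitrary, the lemma follows.
\end{proof}

%=========================================================================%
\subsection{Vanishing of the spectrum}
%=========================================================================%

\begin{proof}[Proof of Proposition~\ref{prop-vanish}]
With $j$ and $\xi$ fixed as above, average over the labels using the regular
element:
\[
    f_n=\sum_{S_1,\dots,S_n}r_{S_1}\cdots r_{S_n}\,F_{S_1,\dots,S_n}.
\]
This function is symmetric, and is holomorphic on $\C^n$ by
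Lemma~\ref{lem-collide}. The identity $r^2=r$ of~\eqref{eq-r} reads
\[
    \sum_{S_1,S_2}r_{S_1}r_{S_2}\,[S_1\ox S_2:T]=r_T,
\]
so the collision formula shows that the $f_n$ satisfy the hypothesis of
Lemma~\ref{lem-ran}. Every local system on $U_1=\C$ is constant, and so $f_1=0$.
Therefore $f_n=0$ for all $n$.

Now let $v$ be any tangent vector to $U_n$ at a point $z$. By Lagrange
interpolation $v=\xi_n(z)$ for some polynomial $\xi$. We conclude that
\[
    \sum_{S_1,\dots,S_n}r_{S_1}\cdots r_{S_n}
    \sum_{\lambda\in\Sp_{V(S_1,\dots,S_n)}(v)}\lambda^j=0
    \qquad\text{for all }j\geq1.
\]
Let $\lambda_1,\dots,\lambda_h$ be the distinct non-zero numbers occurring in
these spectra. Collecting terms gives $\sum_i a_i\lambda_i^j=0$ for all
$j\geq1$, and every $a_i$ is positive because every $r_S$ is. The matrix
$(\lambda_i^j)_{1\leq i,j\leq h}$ is invertible, so $h=0$.
\end{proof}

%=========================================================================%
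\section{Finiteness of the braid images}\label{sec-finite}
%=========================================================================%

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\lambda\in k$ be an eigenvalue of a pure braid acting on
$V(X_1,\dots,X_n)$. By (V1) it is an eigenvalue on some $V(S_1,\dots,S_n)$, and
so $\lambda\in k_0$.

Suppose that $\lambda$ is transcendental over $\F_p$, and extend it to a
transcendence basis of $k_0$. This basis is countable, while $\Omega$ is
algebraically closed of uncountable transcendence degree. So there is an
embedding $\iota:k_0\to\Omega$ with $\iota(\lambda)=\tau^{-1}$. By
Proposition~\ref{prop-vanish} and (S4) we have $|\iota(\lambda)|=1$, which is a
contradiction.

Thus all eigenvalues are algebraic over $\F_p$, and so are roots of unity. In
characteristic $p$ it follows that each pure braid acts on $V(X_1,\dots,X_n)$
with finite order. A finitely generated periodic linear group over any field is
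finite~\cite[Ch.~4]{W}. Hence the image of $P_n$ is finite. Since $\Hom(Q,-)$ is
faithful, this is also the image of $P_n$ in $\Aut(X_1\ox\cdots\ox X_n)$. The
last assertion holds because $P_n$ has finite index in $B_n$.
\end{proof}

Finiteness of the category cannot be omitted. The Temperley--Lieb category over
$\overline{\F_p(q)}$, with $q$ transcendental, is braided and semisimple, and
already $B_2$ has infinite image there. In particular the Jones polynomial takes
transcendental values. The next corollary shows that nothing of this kind comes
from a finite category.

\begin{corollary}\label{cor-links}
If $\B$ is a ribbon finite tensor category in characteristic $p$, then the
Reshetikhin--Turaev invariant of any framed link coloured by an object $X$ is
algebraic over $\F_p$.
\end{corollary}

\begin{proof}
The invariant is the categorical trace of a braid acting on $Y=X^{\ox n}$ for
some $n$. Nilpotent endomorphisms have trace zero, so it equals
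$\sum_\lambda\lambda\dim(Y_\lambda)$. The eigenvalues $\lambda$ are algebraic by
Theorem~\ref{thm-main}. The categorical dimensions are algebraic because they
are values of a ring homomorphism on the Grothendieck ring, which is a finitely
generated abelian group.
\end{proof}

%=========================================================================%
\section{Weak Hopf algebras and weak Hopf monoids}\label{sec-weak}
%=========================================================================%

The unit object for a weak Hopf algebra need not be simple, so we first note
that Theorem~\ref{thm-main} holds for braided finite \emph{multitensor}
categories. Indeed, the unit of such a category is a direct sum of simple
objects $I_a$~\cite[\S4.3]{EGNO}. The braiding gives
$I_a\ox X\ox I_b\cong X\ox I_a\ox I_b=0$ for $a\neq b$. So the category is a
direct sum of braided finite tensor categories, and the theorem applies to each
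summand.

%=========================================================================%
\subsection{Quasitriangular weak Hopf algebras}
%=========================================================================%

Let $H=(H,\mu,\eta,\delta,\epsilon,\nu)$ be a finite dimensional weak Hopf
algebra with a quasitriangular structure $R$ and weak inverse $\bar R$, as
in~\cite{NTV}. Its finite dimensional modules form a braided finite multitensor
category. The product $M_1\odot\cdots\odot M_n$ is the image, in
$M_1\ox_k\cdots\ox_k M_n$, of the idempotent $e_n$ obtained by applying the
iterated comultiplication to $1$. The braiding is the action of $R$ followed by
the flip.

\begin{proof}[Proof of Theorem~\ref{thm-uniform}]
The axioms for $(\mu,\eta,\delta,\epsilon,\nu,R,\bar R)$ on a space of dimension
$D$ are polynomial equations in the structure constants. They define an affine
scheme of finite type over $\overline{\F}_p$. Let $Z_1,\dots,Z_t$ be its
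irreducible components, with their reduced structures. After a choice of basis,
every $H$ in the theorem is a point of some $Z_a$.

Extend the action of $B_n$ on $H^{\odot n}$ to the full tensor power by letting
it act trivially on the image of $1-e_n$. The generators and their inverses then
act by matrices whose entries are polynomials in the structure constants. So for
each $a$ we have a homomorphism
\[
    \rho_{a,n}:B_n\longrightarrow GL_{D^n}\big(\mathcal{O}(Z_a)\big).
\]
The ring $\mathcal{O}(Z_a)$ is a domain. Applying Theorem~\ref{thm-main} over
the algebraic closure of its field of fractions, we see that $\rho_{a,n}$ has
finite image.

(i) The subgroup $P_n\cap\bigcap_a\ker\rho_{a,n}$ has finite index in $P_n$, and
acts trivially on $H^{\odot n}$ for every $H$. Pure braids act naturally in each
variable, the product $\odot$ is exact, and each $M_i$ is a quotient of a direct
sum of copies of $H$. So this subgroup acts trivially on
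$M_1\odot\cdots\odot M_n$.

(ii) Each $\rho_{a,n}(\beta)$ has finite order, so the coefficients of its
characteristic polynomial are algebraic over $\overline{\F}_p$. They are
therefore constant on $Z_a$. The rank of the idempotent $e_n$ is also constant
on $Z_a$. Hence the characteristic polynomial of $\beta$ on $H^{\odot n}$ is the
same for all $H$ in $Z_a$. Choose an $\overline{\F}_p$-point $H_a$ of each
$Z_a$. By the Brauer--Nesbitt theorem, the $t$ sequences formed by the
semisimplifications of the $H_a^{\odot n}$ give the required list.
\end{proof}

A fusion category is the category of modules over a weak Hopf algebra whose
dimension depends only on the fusion rules~\cite{H}. Its centre is the category
of modules over the double of that algebra, which is quasitriangular and has at
most the square of its dimension~\cite{NTV}. This justifies the remark on fusion
categories made after Theorem~\ref{thm-uniform}.

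%=========================================================================%
\subsection{Weak Hopf monoids}
%=========================================================================%

We finish with the weak Hopf monoids of~\cite{PS}.

\begin{corollary}
Let $\V$ be a braided finite tensor category over an algebraically closed field
of characteristic $p$, and let $H$ be a weak Hopf monoid in $\V$ with invertible
antipode. Then the centre of $\Comod(H)$ has property F.
\end{corollary}

\begin{proof}
The category $\Comod(H)$ is finite abelian, being the category of modules over
the monoid $H^*$ in $\V$. By~\cite[\S4]{PS} it is monoidal and has left duals.
Its tensor product is a natural retract of that of $\V$, and so is bilinear and
exact in each variable.

The coaction on a left dual $M^*$ is obtained by transposing the coaction on $M$
and applying the antipode. As the antipode is an invertible anti-comonoid
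morphism, this is a bijection between the coactions on $M$ and those on $M^*$.
So every comodule is a left dual, which means that every comodule has a right
dual. Thus $\Comod(H)$ is a finite multitensor category. Its centre is a braided
finite multitensor category~\cite[\S7.13]{EGNO}, to which
Theorem~\ref{thm-main} applies.
\end{proof}

%=========================================================================%
\appendix
%=========================================================================%

%=========================================================================%
\section{Pluriharmonic norms}\label{app-norms}
%=========================================================================%

Here we recall the definitions, and state the known results, on which
Proposition~\ref{prop-spec} rests. Let $K$ be a non-archimedean local field.

%=========================================================================%
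\subsection{The space of norms}
%=========================================================================%

Let $A$ be a finite dimensional $K$-vector space. A basis $v_1,\dots,v_N$ is
\emph{orthogonal} for an ultrametric norm on $A$ if
\[
    \Big\|\sum a_iv_i\Big\|=\max_i|a_i|\,\|v_i\|.
\]
The set $\N(A)$ of all ultrametric norms is the extended Bruhat--Tits building
of $GL(A)$. The norms with a given orthogonal basis form an apartment, with
Euclidean coordinates $\log\|v_i\|$. Any two norms lie in a common apartment,
and $\N(A)$ is a complete CAT(0) space.

A \emph{norm} on a $K$-local system $V$ over a complex manifold $Y$ is a family
of norms on the fibres. Locally it is a map from $Y$ to $\N(A)$. It is
\emph{pluriharmonic} if this map is locally Lipschitz and its composite with
every holomorphic disc is harmonic, that is, locally energy minimizing.

There are natural maps
\[
    \N(A')\times\N(A'')\longrightarrow\N(A'\oplus A'')
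    \qquad\text{and}\qquad
    \N(A)\longrightarrow\N(A\ox_KK'),
\]
where $K'$ is a finite extension of $K$. The first takes the maximum of two
norms, and the second keeps orthogonal bases orthogonal. Both are isometric
embeddings with closed convex image. The nearest point projection onto such an
image does not increase distances, so both maps preserve harmonicity.
Multiplication of norms by a positive constant is an isometry. Therefore
pluriharmonic norms are stable under direct sums, finite extensions of $K$, and
rescaling.

%=========================================================================%
\subsection{The characteristic polynomial}
%=========================================================================%

\begin{theorem}\label{thm-quoted}
Let $V$ be a $K$-local system of rank $N$ on a smooth connected complex
projective variety $Y$.
\begin{enumerate}[\upshape (a)]
\item If $V$ is semisimple, then it has a pluriharmonic norm.
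\item Suppose that $V$ has a pluriharmonic norm. Away from a closed set of
Hausdorff codimension at least two, $V$ locally has a flat basis
$v_1,\dots,v_N$ which is orthogonal at each point. The forms
$\omega_i=\partial\log\|v_i\|$ are holomorphic, and the coefficients of
$\prod_i(x-\omega_i)$ extend to holomorphic symmetric differentials on $Y$. The
resulting polynomial is called the \emph{characteristic polynomial} of the norm.
\item The pullback of a pluriharmonic norm along a morphism $Y'\to Y$ of smooth
connected projective varieties is pluriharmonic, and its characteristic
polynomial is the pullback of the original one.
\item Any two pluriharmonic norms on $V$ have the same characteristic
polynomial.
\end{enumerate}
\end{theorem}

Parts (a) and (b) go back to Gromov and Schoen~\cite{GS}, and may be found in
this form in~\cite[\S10]{BBT}. For (c) see~\cite[\S10, in particular
Proposition~10.37]{BBT}. Part (d) follows from~\cite[Theorem~B]{DM}, which says
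that near almost every point the two norms take values in one apartment and
differ there by a translation. The growth condition in that theorem is automatic
on a projective variety.

%=========================================================================%
\section{Proofs of the properties of the spectrum}\label{app-proofs}
%=========================================================================%

We prove Proposition~\ref{prop-spec}, first for projective varieties and then in
general. Fundamental groups of varieties are finitely generated. So finitely
many $\Omega$-local systems, and finitely many maps between them, are always
defined over one finite extension $K$ of $\F_p(\!(\tau)\!)$.

%=========================================================================%
\subsection{Projective varieties}
%=========================================================================%

\begin{lemma}\label{lem-glue}
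Let $0\to V'\to V\to V''\to0$ be an exact sequence of $K$-local systems on a
smooth connected projective variety $Y$. If $V'$ and $V''$ have pluriharmonic
norms, then $V$ has one whose characteristic polynomial is the product of
theirs.
\end{lemma}

\begin{proof}
Cover $Y$ by finitely many balls $O_a$, each relatively compact in a larger
ball. On each larger ball choose a flat splitting $s_a:V''\to V$. The operator
norm of $s_a-s_b:V''\to V'$ is continuous, and hence bounded on $O_a\cap O_b$.
After multiplying the norm of $V'$ by a small constant we may suppose that all
these operator norms are at most $1$. By the ultrametric inequality, the formula
\[
    \|v'+s_a(v'')\|=\max(\|v'\|,\|v''\|)
\]
then gives the same norm on $V$ for each $a$. Locally this is the direct sum of
the two given norms, and the lemma follows.
\end{proof}

By Theorem~\ref{thm-quoted}(a), the lemma, and induction on the length, every
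$K$-local system $V$ on $Y$ has a pluriharmonic norm. For $v\in TY$ define
$\Sp_V(v)$ to be the multiset of roots of the characteristic polynomial
evaluated at $v$. This is independent of the norm by (d). It is independent of
$K$ because extension of the field does not change the forms $\omega_i$.

Property (S1) follows from (b) and Newton's identities, (S2) from
Lemma~\ref{lem-glue}, and (S3) from (c). Suppose that the spectrum is zero. Then
the norm is locally constant away from a closed set of Hausdorff codimension at
least two. The complement of this set is connected and dense, also in the
universal cover, so the norm is constant on the universal cover. The monodromy
operators thus preserve a norm, which gives (S4).

%=========================================================================%
\subsection{Quasi-projective varieties}
%=========================================================================%

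Let $V$ be a local system on $U$. By a \emph{completion} of $(U,V)$ we mean a
connected finite unramified covering $U_1\to U$, together with a smooth
projective variety $Y_1$ containing $U_1$ as a dense open subset, such that the
pullback of $V$ to $U_1$ extends to a local system $V_1$ on $Y_1$. The extension
is unique, since $\pi_1(U_1)\to\pi_1(Y_1)$ is onto.

\begin{lemma}
If $V$ is finite at infinity, then $(U,V)$ has a completion.
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $\overline U$ whose boundary is a
divisor with simple normal crossings, and let $\Gamma$ be the monodromy group of
$V$. Near a point $y\in\overline U$ the fundamental group of $U$ is abelian, and
is generated by loops around the boundary components through $y$. Its image
$I_y$ in $\Gamma$ is therefore finite. Up to conjugacy there are only finitely
many groups $I_y$.

The finitely generated linear group $\Gamma$ is residually finite, by Malcev's
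theorem~\cite[Ch.~4]{W}. So it has a normal subgroup $\Gamma_1$ of finite index
which meets every $I_y$ trivially. Let $U_1\to U$ be the corresponding covering.
By resolution of singularities there is a smooth projective compactification
$Y_1$ of $U_1$, with normal crossing boundary, which maps to $\overline U$. The
monodromy around a boundary divisor of $Y_1$ lies in $\Gamma_1$ and in a
conjugate of some $I_y$, and so is trivial. Hence the local system extends to
$Y_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-spec}]
For $v\in TU$ choose a completion $(U_1,Y_1)$ and a lift $v_1\in TU_1$ of $v$,
and put $\Sp_V(v)=\Sp_{V_1}(v_1)$.

Suppose that $(U_2,Y_2)$ and $v_2$ are another choice. Let $U_3$ be the
component of $U_1\times_UU_2$ to which $v_3=(v_1,v_2)$ is tangent. Choose a
smooth projective compactification $Y_3$ of $U_3$ which maps to both $Y_1$ and
$Y_2$. The pullbacks of $V_1$ and $V_2$ to $Y_3$ agree on $U_3$, and hence are
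isomorphic. By (S3) in the projective case, their spectrum at $v_3$ equals both
$\Sp_{V_1}(v_1)$ and $\Sp_{V_2}(v_2)$. So the spectrum is well defined.

Property (S1) holds because $U_1\to U$ is a local biholomorphism. Property (S2)
holds because a completion for $V$ is also one for each subquotient of $V$. For
(S3), given $f:U'\to U$, take a component of $U'\times_UU_1$ and a smooth
projective compactification of it which maps to $Y_1$. This is a completion of
$(U',f^*V)$, and (S3) follows from the projective case.

Finally, if $\Sp_V$ is zero then $\Sp_{V_1}$ is zero on $TU_1$, and so on $TY_1$
by continuity. Some positive power of any monodromy operator of $V$ is a
monodromy operator of $V_1$. So (S4) also follows from the projective case.
\end{proof}

%=========================================================================%
\end{document}
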